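# The stochastic higher spin six vertex model and the KPZ fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height function of the inhomogeneous stochastic higher spin six vertex model converges to the KPZ fixed point, jointly at any finite number of space-time points and for general initial data. The spins and the row and column parameters may vary arbitrarily within compact ranges. The result includes the regime in which the model is not attractive. The proof rests on a family of exact nonnegative eigenfunctions of the transfer matrix, which converge to minors of the kernel of the fixed point.

**Contents.** 1. Introduction. 2. Stochastic higher spin six vertex model in a half-plane. 3. The KPZ fixed point. 4. Duality and eigenfunctions. 5. Asymptotic estimates. 6. KPZ asymptotics for inhomogeneous vertex models.

## 1. Introduction

Many solvable growth models of the Kardar–Parisi–Zhang (KPZ) class, including ASEP and $q$-TASEP, descend from the stochastic higher spin six vertex model [CP], [BP]. This model has two free parameters in each column and one in each row. Whatever their values, its large scale fluctuations are expected to be those of the KPZ fixed point of Matetski, Quastel and Remenik [MQR].

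Borodin [B] matched the $q$-Laplace transform of the height at one point, for the step boundary condition, with an observable of a Macdonald measure. In two homogeneous cases that reduce to Schur measures he deduced Tracy–Widom asymptotics; the first case was already known from [BCG]. He also asked what happens at several points.

Here we find the full scaling limit, which is Theorem 6.1 below. The parameters enter it through one explicit function $S(x,y;\alpha)$, a sum of one term for each row and one for each column. Its first three derivatives in $\alpha$ give the centering, the space coordinate and the time coordinate. If $H_x(y)$ is the height function and $\mathfrak h$ is the KPZ fixed point, then

$$
H_x(y)\approx S'-N\,\mathfrak h\Big(-\frac{S'''}{2N^3},\ \frac{S''}{2N^2}\Big),\qquad N\to\infty,
$$

in the sense of finite-dimensional distributions. The parameters need not be periodic, ergodic or slowly varying. The initial condition may converge to any upper semicontinuous function of at most linear growth.

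The closest earlier result is due to Aggarwal, Corwin and Hegde [ACH1], [ACH2]. They proved convergence to the fixed point, and to the directed landscape, for the homogeneous spin $1/2$ model and for ASEP; see also [QS] for exclusion processes. Their argument uses the colored model and its monotone couplings. For a spin parameter $s\in(-1,0)$ there is no colored model with nonnegative weights (Remark 2.2), and this already happens in the second example of [B]. For higher spins, the earlier results on KPZ fluctuations at fixed $q$ that I know of concern one point and special initial data, as in [B], [IMS].

Our proof starts from a self-duality whose duality function $D(H,G)$ is essentially the indicator of $H\ge G$. Alternating it with time reversal, we show that the partition function of $k$ ordered random walks below the height function is an exact eigenfunction of every column (Theorem 4.4). In the limit the walks become nonintersecting Brownian motions, so the eigenfunctions become determinants. These are precisely the minors from which the Fredholm determinant of [MQR] is built.

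Several ingredients have precedents. The function $D$ is of the $q$-Krawtchouk type found in [CFG] for ASEP and in [FKZ], [KZ] for vertex models; we prove the version we need. It is also the interaction in the Hall–Littlewood line ensemble [CD]. The case $k=1$ of Theorem 4.4 is a relative of the exponential identity of [R], [EJS]. The idea that tests against finitely many drifted Brownian motions identify the KPZ fixed point is due to Virág [V], who used Baik–Ben Arous–Péché statistics. Apart from classical facts, the only input to the proof is (F1)–(F2) of Section 3.

## 2. Stochastic higher spin six vertex model in a half-plane

We use the model of [B, Section 2], with general data on the left boundary. Fix $q\in(0,1)$. Column $x\ge1$ carries parameters $(\nu_x,b_x)$, and row $y\in\mathbb Z$ carries $u_y>0$. In the notation of [B], $q=Q$, $\nu_x=s_x^2$ and $b_x=-s_x\xi_x$.

Suppose $i\ge 0$ paths enter the vertex $(x,y)$ from below and $j\in\{0,1\}$ from the left. Then $i'$ paths leave upward and $j'$ to the right with probability $L(i,j;i',j')$. With $\nu=\nu_x$ and $b=b_xu_y$, the nonzero weights are

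$$
\begin{aligned}
L(i,0;i,0)&=\frac{1+bq^i}{1+b}, & L(i,0;i-1,1)&=\frac{b(1-q^i)}{1+b},\\
L(i,1;i,1)&=\frac{b+\nu q^i}{1+b}, & L(i,1;i+1,0)&=\frac{1-\nu q^i}{1+b}.
\end{aligned}\tag{2.1}
$$

**Definition 2.1.** Let $\kappa>0$. The parameters are *$\kappa$-regular* if $\kappa\le u_y\le\kappa^{-1}$, $|b_x|\le\kappa^{-1}$, and every column is of one of two types:

- *finite*: $\nu_x=q^{-m}$ for an integer $m=m_x\ge1$, and $b_xu_y\le-(1+\kappa)\nu_x$ for all $y$;
- *infinite*: $0\le\nu_x\le1-\kappa$ and $b_x\ge1+\kappa$.

The *allowed* vertical occupation numbers are $0,\dots,m$ in the first case and all of $\mathbb Z_{\ge0}$ in the second.

These are the positivity conditions of [B], made uniform, together with the normalization $b_x>1$ for infinite columns. It is a normalization because the substitution

$$
(b_x,u_y)\mapsto(e^{-\alpha}b_x,\,e^{\alpha}u_y)\tag{2.2}
$$

does not change the model. Different choices of $\alpha$ will select different directions of observation. From now on the parameters are $\kappa$-regular, and constants $c,C>0$ depend on them only through $q$ and $\kappa$.

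A *profile* is a function $H:\mathbb Z\to\mathbb Z$ with $\nabla H(y):=H(y)-H(y-1)\in\{0,1\}$. Given a profile $H_0$ that is constant far below, let paths enter column 1 in the rows where $\nabla H_0=1$, with no other incoming paths. Define profiles $H_x$ by requiring that $H_{x-1}(y)-H_x(y)$ be the number of paths leaving $(x,y)$ upward. Then $(H_x)$ is a Markov chain. For the *step* data $H_0(y)=\max(y,0)$, the height function of [B] at $(x+1,y)$ equals $H_x(y)$.

**Remark 2.2.** Consider an infinite column with $\nu>0$. If a single path enters it, in row 2, then the outgoing edge in row 2 is occupied with probability $(b+\nu)/(1+b)$. Adding a path in row 1 strictly decreases this probability. So the model is not attractive, and it has no two-color extension with nonnegative weights.

Set

$$
\omega_x(i)=\frac{(\nu_x;q)_i}{(q;q)_i}\,b_x^{-i},\qquad
Z_x(\alpha)=\sum_{i}\omega_x(i)e^{\alpha i}=\frac{(\nu_xe^\alpha/b_x;q)_\infty}{(e^\alpha/b_x;q)_\infty}.
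$$

The weight $\omega_x(i)$ is positive for allowed $i$, and we take it to be zero otherwise. From (2.1),

$$
\omega_x(i)\,u_y^{\,j}\,L(i,j;i',j')=\omega_x(i')\,u_y^{\,j'}\,L(i',j';i,j).\tag{2.3}
$$

Define $A_y(\alpha)=\log(1+u_ye^\alpha)$, $B_x(\alpha)=\log Z_x(\alpha)$, and

$$
S(x,y;\alpha)=\sum_{v=1}^{y}A_v(\alpha)-\sum_{v=1}^{x}B_v(\alpha),
$$

where $\sum_1^y=-\sum_{y+1}^0$ for $y<0$. Derivatives of these functions are in $\alpha$, and are taken at $\alpha=0$ unless an argument is shown. Put $\rho_y=A_y'=u_y/(1+u_y)$. The substitution (2.2) shifts the argument of $S$ by $\alpha$.

**Lemma 2.3.** *For $|\alpha|\le c$, the first four derivatives of $A_y$ and $B_x$ are bounded by $C$, and $A_y''(\alpha),B_x''(\alpha)\ge c$. If $\Delta=S(x,y;\cdot)-S(x^-,y^-;\cdot)$ and $M=x-x^-\ge0$, then*

$$
c|y-y^-|\le|\Delta''(\alpha)|+CM,\qquad -\Delta'''\ge cM-|\Delta''|.\tag{2.4}
$$

*Proof.* For a finite column,

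$$
B_x(\alpha)=\sum_{n=0}^{m-1}\log(1+\gamma_ne^\alpha),\qquad \kappa\le\gamma_n:=-\frac{\nu_xq^n}{b_x}\le \frac{u_y}{1+\kappa},
$$

and $m$ is bounded. For an infinite column,

$$
B_x(\alpha)=\sum_{n\ge1}\frac{1-\nu_x^n}{n(1-q^n)}\Big(\frac{e^\alpha}{b_x}\Big)^n .
$$

This gives all the claims except the last inequality.

We have $A_y'''/A_y''=1-2\rho_y$. The ratio $B_x'''/B_x''$ is an average of the numbers $1-2\gamma_n/(1+\gamma_n)$ in the finite case, and is at least 1 in the infinite case. So it is at least $\theta+c$, where $\theta=\sup_y(1-2\rho_y)\in[-1,1]$. For $y\ge y^-$, summing gives $-\Delta'''\ge cM-\theta\Delta''$. For $y<y^-$, use $A_v'''\ge-A_v''$ instead. ∎

Let $N$ be a large real number, on which the parameters and $H_0$ may depend. Our coordinates are

$$
X(x,y)=\frac{S''(x,y)}{2N^2},\qquad T(x,y)=-\frac{S'''(x,y)}{2N^3},\qquad
h_x\big(X(x,y)\big)=\frac{S'(x,y)-H_x(y)}{N}.\tag{2.5}
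$$

We extend $h_x$ to $\mathbb R$ by linear interpolation. Any other profile $G$ at position $x$ is rescaled in the same way to a function $g$.

Let $y_x$ be the first row with $X(x,y)\ge0$, and put $t_x=T(x,y_x)$. By Lemma 2.3,

$$
c(x-x^-)-C\le N^3(t_x-t_{x^-})\le C(x-x^-+1),\qquad x\ge x^- .\tag{2.6}
$$

The next lemma says that a single column cannot lower a profile by much.

**Lemma 2.4.** *There is $\eta>0$, with $\rho_y+2\eta<1$ for all $y$, such that the following holds. The step $H\mapsto H'$ across any column can be realized together with variables $V_y\ge0$ that are independent of $H$ and satisfy $\mathbb P(V_y>r)\le Ce^{-cr}$, in such a way that*

$$
H\ge\lambda\quad\Longrightarrow\quad H'(y)\ge\lambda(y)-V_y\ \text{ for all }y,
$$

*for every $\lambda:\mathbb Z\to\mathbb R$ with $\nabla\lambda(y)\le\rho_y+\eta$.*

*Proof.* For a finite column take $V_y=m$.

In an infinite column, a path exits to the right with probability at least $(1-q^i)b/(1+b)$. For suitable $\eta$ and $i_0$, this is at least $\rho_y+2\eta$ whenever $i\ge i_0$. Take independent Bernoulli$(\rho_y+2\eta)$ variables $\xi_y$, coupled so that a path exits whenever $i\ge i_0$ and $\xi_y=1$.

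Let $y'\le y$ be the last row with $H(y')-H'(y')<i_0$. Then $H'(y)\ge H(y')-i_0-1+\sum_{y'<v\le y}\xi_v$. So we can take

$$
V_y=i_0+1+\sup_{y'\le y}\sum_{y'<v\le y}(\rho_v+\eta-\xi_v),
$$

which has exponential tails by Hoeffding's inequality. ∎

Let $\mathcal S$ be the set of profiles that are constant far below and satisfy

$$
\liminf_{y\to\infty}\frac1y\Big(H(y)-\sum_{v=1}^y\rho_v\Big)\ge\eta .
$$

By Lemma 2.4 and the Borel–Cantelli lemma, the chain almost surely stays in $\mathcal S$ if it starts there.

The *reversed chain* $G_x\mapsto G_{x-1}$ is the same model rotated by $180^\circ$. Paths enter a vertex from above and from the right, and leave it according to (2.1). Its state space is $\mathcal S^*$, the rotated version of $\mathcal S$, and its profiles are constant far above. The map $G\mapsto-G(-\,\cdot)$ turns it into a forward chain with $\kappa$-regular parameters.

## 3. The KPZ fixed point

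We recall two facts from [MQR] and derive from them a criterion for recognizing the fixed point.

The upper semicontinuous functions $\mathbb R\to[-\infty,\infty]$ form a compact metrizable space under local convergence of hypographs. This is the topology we use. Let $\mathrm{UC}$ consist of those $h\not\equiv-\infty$ that satisfy a linear bound $h(X)\le C(1+|X|)$. Brownian motions have variance 2 per unit time, and $p_X$ denotes their heat kernel. Put

$$
\Gamma=\{z:\operatorname{Re}z>0,\ \operatorname{Re}z^2=1/4\},\qquad
\mathbf S_{s,X}(u)=\frac1{2\pi\mathbf i}\int_\Gamma e^{sz^3/3+Xz^2+uz}\,dz,
$$

with $\Gamma$ oriented upward. The following is contained in [MQR, Sections 3 and 4].

**(F1)** The KPZ fixed point $\mathfrak h(s,\cdot)$ is a Markov process on $\mathrm{UC}$. It is continuous in space for $s>0$, and it tends in probability to its initial condition as $s\downarrow0$. For compact intervals $I_1,\dots,I_n$, possibly points, the probability $\mathbb P_h(\max_{I_i}\mathfrak h(s,\cdot)\le r_i\text{ for all }i)$ is jointly continuous in $s>0$, the $r_i$, and $h\in\mathrm{UC}$ subject to a common linear bound.

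**(F2)** Fix $X_1<\dots<X_n$ and $r_1,\dots,r_n$, and let $F(s,h)=\mathbb P_h(\mathfrak h(s,X_i)\le r_i\text{ for all }i)$. Suppose $h=-\infty$ outside $[-\ell,\ell]$. Let $P^{\rm hit}$ be the Brownian transition density over $[-\ell,\ell]$, restricted to paths that meet the hypograph of $h$. Then $F(s,h)=\det(1-\mathbf K)$ on $\bigoplus_iL^2(r_i,\infty)$, where

$$
\mathbf K(i,a;j,a')=-\mathbf 1_{i<j}\,p_{X_j-X_i}(a-a')+\iint\mathbf S_{s,-\ell-X_i}(u-a)\,P^{\rm hit}(u,v)\,\mathbf S_{s,X_j-\ell}(v-a')\,du\,dv .
$$

Consider the compact sets

$$
\mathcal K_R=\{h:\ h(X)\le R-|X|\text{ for all }X,\ \ \sup h\ge-R\}.
$$

Let $W$ be a two-sided Brownian motion with $W(0)=0$, and put $W_{z,w}(X)=W(X)+2zX_-+2wX_+$, where $X_\pm=\max(\pm X,0)$. For $h\in\mathcal K_R$ and small real $z,w$, define

$$
K_h(z,w)=\frac{1}{z+w}\,\mathbb E\exp\big((z+w)\sup(h-W_{z,w})\big).
$$

Give the function $g=r+W_{z,w}$ the weight $e^{(z+w)r}dr$. If $z+w>0$, then $K_h$ is the mass of those $g$ that meet the hypograph of $h$. If $z+w<0$, then $-K_h$ is the mass of $\{g>h\}$. By Girsanov's theorem, the restriction of this measure to $[-\ell,\ell]$ has density

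$$
e^{zg(-\ell)-z^2\ell}\;e^{wg(\ell)-w^2\ell}\tag{3.1}
$$

with respect to the measure $\mathfrak m$ that corresponds to $z=w=0$.

**Lemma 3.1.** *There is an absolute constant $\varepsilon_0\in(0,1/4)$ such that, uniformly in $h\in\mathcal K_R$:*

*(a) $(z+w)K_h$ extends to a bounded analytic function on $|z|,|w|<\varepsilon_0$.*

*(b) $K_h$ extends from $(0,\varepsilon_0)^2$ to a locally bounded analytic function on $\Omega^2$, where $\Omega=\{z:|\operatorname{Re}z^2|<\operatorname{Re}z\}$. On $\Gamma^2$ it is bounded by $Ce^{C(|z|^2+|w|^2)}$.*

*Both extensions are continuous in $h\in\mathcal K_R$.*

*Proof.* (a) For integer $\ell\ge2R$, let $Y_\ell=\sup_{[-\ell,\ell]}(h-W)$, and let $\mathcal E_\ell$ be (3.1) with $g=W$. The functions $\mathbb E[e^{(z+w)Y_\ell}\mathcal E_\ell]$ are entire, and for small real $z,w$ they converge to $(z+w)K_h$. Two consecutive ones differ by

$$
\mathbb E\big[(e^{(z+w)Y_{\ell+1}}-e^{(z+w)Y_\ell})\,\mathcal E_{\ell+1}\big].
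$$

We have $\mathbb P(Y_{\ell+1}\ne Y_\ell)\le C_Re^{-c\ell}$ and $\mathbb P(|Y_\ell|>r)\le C_Re^{-cr}$, with $c$ absolute. Also $\|\mathcal E_\ell\|_4\le e^{C\varepsilon_0^2\ell}$. For small $\varepsilon_0$, Hölder's inequality shows that the differences decay geometrically.

(b) Let $\chi_i$ indicate that $g$ meets the hypograph over $[i,i+1]$. The indicator that it does so over $[-\ell,\ell]$ equals

$$
\sum_i\chi_i-\sum_{i<j}\chi_i\chi_j\prod_{i<l<j}(1-\chi_l),\qquad -\ell\le i,j<\ell .
$$

Integrate this against (3.1). In the term indexed by $i\le j$, integrating out $g$ outside $[i,j+1]$ replaces (3.1) by $e^{zg(i)+z^2i}\,e^{wg(j+1)-w^2(j+1)}$. With $a=\operatorname{Re}z$,

$$
\big\|\chi_i\,e^{zg(i)+z^2i}\big\|^2_{L^2(\mathfrak m)}\le\frac{e^{2|i||\operatorname{Re}z^2|+2a(R+1-|i|)}}{2a}\ \mathbb E\,e^{2a\max_{[0,1]}W},
$$

and the last expectation is at most $2e^{4a^2}$. A similar bound holds for the factor containing $w$ and $\chi_j$. By the Cauchy–Schwarz inequality, the sum over all $i\le j$ converges locally uniformly on $\Omega^2$, with the stated bound on $\Gamma^2$. For small positive $z,w$ it equals $K_h$.

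Continuity in $h$ holds for small real $z,w$ by dominated convergence. It extends by Vitali's theorem, since $\Omega$ is connected. ∎

Call $(\mathbf z,\mathbf w)\in\mathbb R^k\times\mathbb R^k$ *admissible* if $-\varepsilon_0<z_1<\dots<z_k<0$ and $-\varepsilon_0<w_1<\dots<w_k<0$. Put

$$
\mathcal D(h)=\det[-K_h(z_i,w_j)]_{i,j=1}^k,\qquad \Lambda=\frac13\sum_{j=1}^k(z_j^3+w_j^3).
$$

**Lemma 3.2.** *Let $(\mathbf z,\mathbf w)$ be admissible, let $h\in\mathcal K_R$, and let $g_j=r_j+W^{(j)}_{z_j,w_j}$ with independent $W^{(j)}$. Then*

$$
\mathcal D(h)=\int_{\mathbb R^k}\mathbb P(h<g_1<\dots<g_k\text{ on }\mathbb R)\prod_{j=1}^ke^{(z_j+w_j)r_j}\,dr_j .\tag{3.2}
$$

*Proof.* First replace $h$ by $-\infty$ outside $[-\ell,\ell]$. Then $-K_h$ is the integral of (3.1) against the transition density killed on the hypograph. The Andréief identity and the Karlin–McGregor formula give (3.2), with the event restricted to $[-\ell,\ell]$ and with the extra factor

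$$
\frac{\det[e^{z_ig_j(-\ell)}]}{\prod_je^{z_jg_j(-\ell)}}\cdot\frac{\det[e^{w_ig_j(\ell)}]}{\prod_je^{w_jg_j(\ell)}} .
$$

By the rearrangement inequality, this factor is at most $(k!)^2$ in absolute value on the event. It tends to 1 as $\ell\to\infty$, because the drifts are strictly ordered. The event forces every $g_j$ to exceed $-R$ at a maximum point of $h$, and this condition defines a set of finite measure. Dominated convergence finishes the proof. ∎

**Proposition 3.3.** *Let $f\in\mathcal K_R$, and let $(\tau,h)$ be a random element of $[0,t]\times\mathcal K_R$. Suppose that $\mathbb E[e^{-\tau\Lambda}\mathcal D(h)]=\mathcal D(f)$ for all $k$ and all admissible $(\mathbf z,\mathbf w)$. Then*

$$
\mathbb E\,F(t+s-\tau,h)=F(t+s,f)\qquad\text{for every }s>0 .
$$

*Proof.* Multiply the hypothesis by $\prod_{i,j}(z_i+w_j)$. By Lemma 3.1(a) it extends to small positive $z_i,w_j$. By Lemma 3.1(b) it then extends to $\Omega^{2k}$, and in particular it holds on $\Gamma^{2k}$.

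The second term of the kernel in (F2) equals

$$
\frac1{(2\pi\mathbf i)^2}\int_\Gamma\int_\Gamma e^{s(z^3+w^3)/3-X_iz^2+X_jw^2-za-wa'}K_h(z,w)\,dz\,dw .\tag{3.3}
$$

Since $\operatorname{Re}z^3\le C-c|z|^3$ and $\operatorname{Re}z\ge1/2$ on $\Gamma$, this is $O(e^{-(a+a')/2})$. The bound is uniform in $h\in\mathcal K_R$ and in $s$ in compact subsets of $(0,\infty)$.

After conjugation by $e^{(ia-ja')/(4n)}$, the whole kernel is $O(e^{-a/(4n)})$. By Hadamard's inequality the Fredholm series converges with the same uniformity. By truncation and (F1), it therefore represents $F(s,h)$ for every $h\in\mathcal K_R$.

Expand each determinant in the series into minors of the two terms of $\mathbf K$. A $k\times k$ minor of (3.3) is an integral of $e^{s\Lambda}\mathcal D(h)$ over $\Gamma^{2k}$, against a function that does not depend on $(s,h)$. So the asserted identity holds term by term. ∎

## 4. Duality and eigenfunctions

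All identities in this section are exact. We work in one column and omit its index. Primes on profiles indicate the right side of the column.

For allowed $i,k$, for $j,l\in\{0,1\}$, and for $n\ge0$, define

$$
\delta(j,l;n)=1-j(1-l)q^n,\qquad
d(i,k;n)=\sum_{r=0}^i\frac{(q^{-i};q)_r(\nu q^k;q)_r}{(\nu;q)_r(q;q)_r}\,q^{(n+1)r}.\tag{4.1}
$$

Both functions are set to zero for $n<0$. Write $(\nu q^k;q)_r/(\nu;q)_r=(\nu q^r;q)_k/(\nu;q)_k$ and apply the $q$-binomial theorem twice. For $n\ge 0$ this gives

$$
d(i,k;n)=\frac1{(\nu;q)_k}\sum_{p=0}^k(-\nu)^pq^{p(p-1)/2}\binom kp_q\,(q^{n+p+1-i};q)_i .\tag{4.2}
$$

The last factor lies in $[0,1]$ and vanishes if $n+p<i$. Its coefficients sum to 1, and the sum of their absolute values is bounded. Hence

$$
d(i,k;n)=0\ \text{ if }n-i+k<0,\qquad |d(i,k;n)-1|\le C\min(1,q^{n-i}).\tag{4.3}
$$

**Lemma 4.1.** *For allowed $i,k$, for $j,l\in\{0,1\}$ and for $n\in\mathbb Z$,*

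$$
\sum_{i',j'}L(i,j;i',j')\,d(i',k;n)\,\delta(j',l;n-i'+k)=\sum_{k',l'}L(k,l;k',l')\,\delta(j,l';n)\,d(i,k';n-j+l').
$$

*Proof.* For $n<0$ both sides vanish. For $n\ge0$, whenever one factor has a negative last argument, the other factor vanishes. So it suffices to prove the identity for polynomials in $\zeta=q^n$.

Take $\nu$ generic. Write $I=q^i$, $J=q^k$, and let $d(\zeta)=d_{i,k}(\zeta)$ be the sum in (4.1). We have the contiguous relations

$$
\begin{aligned}
(1-I)\,d_{i-1,k}(\zeta)&=d(q\zeta)-I\,d(\zeta),\\
(1-\nu J)\,d_{i,k+1}(\zeta)&=d(\zeta)-\nu J\,d(q\zeta),\\
(1-J)\,d_{i,k-1}(\zeta)&=(1-\zeta J/I)\,d(\zeta)-J(1-\zeta)\,d(\zeta/q),\\
(1-\nu I)\,d_{i+1,k}(\zeta)&=(1-\zeta)\,d(\zeta/q)-\nu(I-\zeta J)\,d(\zeta).
\end{aligned}
$$

The first two are immediate from the coefficients. For the last two, compare the coefficients of $\zeta^r$, $r\ge1$, and put $v=q^{r-1}$. After common factors are removed, they reduce to the elementary identities

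$$
\begin{aligned}
(1-J)\Big(1-\frac{\nu J}q\Big)&=(1-\nu Jv)\Big(1-\frac J{qv}\Big)+\frac{J(1-\nu v)(1-qv)}{qv},\\
(1-\nu I)\Big(1-\frac1{qI}\Big)&=\Big(1-\frac vI\Big)\Big(\frac1{qv}-\nu I\Big)-\frac{(1-\nu v)(1-qv)}{qv}.
\end{aligned}
$$

Substitute the four relations into the lemma. Each side, multiplied by $1+b$, becomes the following expression.

| $(j,l)$ | common value |
|---|---|
| $(0,0)$ | $(1+bq\zeta J)\,d(\zeta)+b(1-q\zeta J/I)\,d(q\zeta)$ |
| $(0,1)$ | $d(\zeta)+b\,d(q\zeta)$ |
| $(1,0)$ | $b(1-\zeta J/I)\,d(\zeta)+(1-\zeta)\,d(\zeta/q)$ |
| $(1,1)$ | $(b+\nu\zeta J)\,d(\zeta)+(1-\zeta)\,d(\zeta/q)$ |

Finally, let $\nu\to q^{-m}$ with $i,k\le m$. The values $d(m+1,k;n)$ and $d(i,m+1;n)$ stay finite, by (4.2) and (4.1) respectively. Their coefficient $1-\nu q^m$ tends to zero, so these terms drop out. ∎

For profiles $H,G$ define

$$
D_\ell(H,G)=\prod_{-\ell<y\le\ell}\delta\big(\nabla H(y),\nabla G(y);H(y)-G(y)\big),\qquad D=\lim_{\ell\to\infty}D_\ell .
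$$

The limit is decreasing, and

$$
0\le D(H,G)\le\mathbf 1_{H\ge G},\qquad 1-D(H,G)\le\sum_yq^{H(y)-G(y)}.\tag{4.4}
$$

Now restrict all profiles to $[-\ell,\ell]$. Let $H,G$ lie to the left of the column and $H',G'$ to its right. Put $c=H-H'$ and $e=G-G'$, and define

$$
\begin{aligned}
\mathsf P(H,H')&=\prod_{-\ell<y\le\ell}L\big(c(y-1),\nabla H(y);c(y),\nabla H'(y)\big),\\
\mathsf P^*(G',G)&=\prod_{-\ell<y\le\ell}L\big(e(y),\nabla G'(y);e(y-1),\nabla G(y)\big).
\end{aligned}
$$

These are taken to be zero unless all occupation numbers are allowed. The first is a probability distribution in $H'$ for each allowed value of $c(-\ell)$. The second is a probability distribution in $G$ for each allowed value of $e(\ell)$. Write $d_y=d(c(y),e(y);H(y)-G(y))$.

**Lemma 4.2.** *Fix $H$, $G'$, $H'(-\ell)$ and $G(\ell)$, with $c(-\ell)$ and $e(\ell)$ allowed. Then*

$$
\sum_{H'}\mathsf P(H,H')\,d_\ell\,D_\ell(H',G')=\sum_G\mathsf P^*(G',G)\,D_\ell(H,G)\,d_{-\ell}.
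$$

*Proof.* For $-\ell\le y\le\ell$, form the product of:

- the forward weights and the $\delta$-factors of $(H',G')$ in the rows up to $y$;
- the reversed weights and the $\delta$-factors of $(H,G)$ in the rows above $y$;
- the factor $d_y$.

Let $\Sigma_y$ be its sum over $H'(v)$ for $-\ell<v\le y$, and over $G(v)$ for $y\le v<\ell$. Lemma 4.1 in row $y$ says that $\Sigma_y=\Sigma_{y-1}$. Here we use that $d$ and $\delta$ do not depend on $u_y$. The claim is $\Sigma_\ell=\Sigma_{-\ell}$. ∎

**Proposition 4.3.** *Let $x^-<x$. Run the forward chain from $H_{x^-}\in\mathcal S$ and the reversed chain from $G_x\in\mathcal S^*$. Then*

$$
\mathbb E\,D(H_x,G_x)=\mathbb E\,D(H_{x^-},G_{x^-}).
$$

*Proof.* It is enough to treat one column. Apply Lemma 4.2 with $c(-\ell)=e(\ell)=0$. Both $H'(\ell)-G'(\ell)$ and $H(-\ell)-G(-\ell)$ tend to $+\infty$. By (4.3), the factors $d_{\pm\ell}$ are bounded and tend to 1. ∎

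For small $\alpha,\beta$, let $\mu_{\alpha,\beta}$ be the following infinite measure on profiles. The value $G(0)$ has weight $e^{(\beta-\alpha)G(0)}$. The increments are independent Bernoulli variables, with means $A_y'(\alpha)$ for $y\le0$ and $A_y'(\beta)$ for $y>0$. Its marginal on $[-\ell,\ell]$ is

$$
\mathcal N_\ell\;U(G)\,e^{\beta G(\ell)-\alpha G(-\ell)},\qquad U(G)=\prod_{-\ell<y\le\ell}u_y^{\nabla G(y)},\tag{4.5}
$$

where $\mathcal N_\ell$ does not depend on $G$. Thus row 0 can be replaced by any row $y$ in the description of the increments, and

$$
\mu_{\alpha,\beta}\big(G(y)=n\big)=\exp\Big((\beta-\alpha)n+\sum_{v=1}^y\big(A_v(\alpha)-A_v(\beta)\big)\Big).\tag{4.6}
$$

**Theorem 4.4.** *Let $H\in\mathcal S$, let $H'$ be its image under the column, and let all $\alpha$'s and $\beta$'s below be sufficiently small in terms of $q$ and $\kappa$.*

*(a) For $\alpha_1<\dots<\alpha_k<\beta_k<\dots<\beta_1$, the function*

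$$
\Phi(H)=\int D(H,G_1)D(G_1,G_2)\cdots D(G_{k-1},G_k)\prod_{j=1}^k\mu_{\alpha_j,\beta_j}(dG_j)
$$

*is finite and satisfies*

$$
\mathbb E\,\Phi(H')=\Phi(H)\prod_{j=1}^k \frac{Z(\alpha_j)}{Z(\beta_j)} .
$$

*(b) For $\beta<\alpha$, the function $\Psi(H)=\int(1-D(H,G))\,\mu_{\alpha,\beta}(dG)\in[0,\infty]$ satisfies $\mathbb E\,\Psi(H')=\Psi(H)\,Z(\alpha)/Z(\beta)$.*

*Proof.* Multiplying (2.3) over the rows gives

$$
\omega(e(-\ell))\,U(G)\,\mathsf P(G,G')=\omega(e(\ell))\,U(G')\,\mathsf P^*(G',G).\tag{4.7}
$$

(a) Put $G_0=H$, $G_0'=H'$ and $e_j=G_j-G_j'$. Take $\ell$ so large that $e_0(-\ell)=0$. Fix the *corner values* $G_j(\ell)$ and $G_j'(-\ell)$ for $1\le j\le k$. Let $d_j^\pm$ be the factor $d_{\pm\ell}$ for the pairs $(G_{j-1},G_{j-1}')$ and $(G_j,G_j')$. Lemma 4.2 and (4.7) give

$$
\begin{aligned}
&\sum_{G_{j-1}'}\mathsf P(G_{j-1},G_{j-1}')\,d_j^+\,\omega(e_j(\ell))\,U(G_j')\,D_\ell(G_{j-1}',G_j')\\
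&\qquad=\sum_{G_j}d_j^-\,\omega(e_j(-\ell))\,U(G_j)\,D_\ell(G_{j-1},G_j)\,\mathsf P(G_j,G_j').
\end{aligned}
$$

This moves the forward kernel from line $j-1$ to line $j$. Apply it for $j=1,\dots,k$ in turn, and at the end sum $\mathsf P(G_k,G_k')$ to 1. We obtain

$$
\begin{aligned}
&\mathbb E\sum_{G_1',\dots,G_k'}\ \prod_{j=1}^kd_j^+\,\omega(e_j(\ell))\,U(G_j')\,D_\ell(G_{j-1}',G_j')\\
&\qquad=\sum_{G_1,\dots,G_k}\ \prod_{j=1}^kd_j^-\,\omega(e_j(-\ell))\,U(G_j)\,D_\ell(G_{j-1},G_j).
\end{aligned}\tag{4.8}
$$

Multiply by $\prod_je^{\beta_jG_j(\ell)-\alpha_jG_j'(-\ell)}$ and by the constants $\mathcal N_\ell$ of (4.5), and sum over the corner values.

On the left, $G_j'$ is now integrated against $\mu_{\alpha_j,\beta_j}$. The variable $e_j(\ell)$ is summed independently, with weight $\omega(e)e^{\beta_je}$ of total mass $Z(\beta_j)$. On the right, $G_j$ is integrated against $\mu_{\alpha_j,\beta_j}$, and $e_j(-\ell)$ has a weight of total mass $Z(\alpha_j)$.

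Both integrands are bounded. They vanish unless all the lines are at most $H(0)$ in row 0, and this set has finite measure because $\beta_j>\alpha_j$. By the law of large numbers and $H,H'\in\mathcal S$, the gaps between consecutive lines at $\pm\ell$ tend to infinity. So $d_j^\pm\to1$ in measure, by (4.3). Letting $\ell\to\infty$ proves (a).

(b) Summing (4.7) with fixed corner values gives

$$
\sum_{G'}\omega(e(\ell))\,U(G')=\sum_G\omega(e(-\ell))\,U(G).
$$

Subtract (4.8) with $k=1$ from this, and sum over the corner values as before. We have $d_1^-D_\ell=D_\ell$, because $e_0(-\ell)=0$. Hence

$$
Z(\beta)\,\mathbb E\!\int\big(1-D_\ell(H',G')\big)\,d\mu_{\alpha,\beta}+\mathrm{Err}_\ell=Z(\alpha)\int\big(1-D_\ell(H,G)\big)\,d\mu_{\alpha,\beta},
$$

where $\mathrm{Err}_\ell$ is the contribution of $D_\ell\,(1-d_1^+)$. By (4.3), (4.6) and $0<\alpha-\beta<\log q^{-1}$,

$$
|\mathrm{Err}_\ell|\le C_{\alpha,\beta}\;\mathbb E\exp\Big(-(\alpha-\beta)H'(\ell)+\sum_{v=1}^\ell\big(A_v(\alpha)-A_v(\beta)\big)\Big).
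$$

Lemma 2.4 gives $H'(\ell)\ge\sum_1^\ell(\rho_v+\eta/2)-C_H-V_\ell$. So $\mathrm{Err}_\ell\to0$ for small $\alpha,\beta$, and monotone convergence proves (b). ∎

## 5. Asymptotic estimates

We now rescale the eigenfunctions and extract the bounds needed to pass to the limit. Throughout, $x\le T_0N^3$ for a fixed $T_0$, and $N$ is sufficiently large. Constants, and the threshold for $N$, may depend on $T_0$ and on the fixed numbers $z,w,a,\theta$ below.

Put $\alpha=z/N$, $\beta=-w/N$, and

$$
\mu^x_{z,w}=N^{-1}\prod_{v=1}^x\frac{Z_v(\beta)}{Z_v(\alpha)}\cdot\mu_{\alpha,\beta}.
$$

Let $\Phi_x$ and $\Psi_x$ be $\Phi(H_x)$ and $\Psi(H_x)$ computed with these measures. We use admissible $(\mathbf z,\mathbf w)$ for $\Phi_x$, and $z,w>0$ for $\Psi_x$. By Theorem 4.4, both are nonnegative martingales in $x$, provided their initial values are finite.

Expand (4.6) by Taylor's formula. For $X=X(x,y)$, and for $r$ in the appropriate lattice of mesh $1/N$, we get

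$$
\mu^x_{z,w}\big(g(X)=r\big)=\frac1N\exp\Big((z+w)r+(z^2-w^2)X-t_x\frac{z^3+w^3}3+O\Big(\frac{1+|X|}N\Big)\Big).\tag{5.1}
$$

Let $\hat g$ be $g$ minus its value in row $y_x$. This is a two-sided walk with independent increments, independent of that value. A step to the right of length $\epsilon=A_y''/(2N^2)$ has logarithmic moment generating function $(2w\theta+\theta^2+O(1/N))\,\epsilon$ at $\theta$. The same holds to the left, with $z$ in place of $w$. Hence $\hat g$ converges in distribution to $W_{z,w}$. For fixed $\theta>0$, Doob's inequality gives

$$
\mathbb P\Big(\sup_X\big(|\hat g(X)-2zX_--2wX_+|-2\theta|X|\big)>r\Big)\le Ce^{-\theta r}.\tag{5.2}
$$

By (4.4), $D=0$ unless $g\ge h$, and for fixed $\varepsilon>0$

$$
g-h\ge v+\varepsilon|X|\ \text{ on }\mathbb R\quad\Longrightarrow\quad1-D\le C_\varepsilon N^2q^{Nv}.\tag{5.3}
$$

Finally, (4.4) and (5.1) show that

$$
\max_{|X|\le R}h_x(X)\ge-R\quad\Longrightarrow\quad\Phi_x\le C_R.\tag{5.4}
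$$

**Lemma 5.1.** *For every $a>0$ there is $a'>a$ with the following property. If $H_0\in\mathcal S$ and $h_0\le R-a'|X|$ for some $R\in\mathbb R$, then for all $r\ge0$*

$$
\mathbb P\big(h_x\le R+r-a|X|\text{ for all }x\le T_0N^3\big)\ge1-Ce^{-r}.
$$

*Proof.* Take $(z,w)=(a+2,1)$, and let $Y=\sup(h_0-\hat g+|X|)$. Then $g-h_0\ge g(0)-Y+|X|$. By (5.1), (5.3) and (5.2), for large enough $a'$,

$$
\Psi_0\le C\,\mathbb E\,e^{(z+w)Y}\le Ce^{(z+w)R}.
$$

On the other hand, $1-D=1$ if $g(X)<h_x(X)$ at some point. So (5.1) gives

$$
\Psi_x\ge c\exp\big((z+w)(h_x(X)+aX)\big)\qquad\text{for all }X\ge0 .
$$

Doob's inequality proves the bound for $X\ge0$. For $X\le0$, exchange $z$ and $w$. ∎

Call $h$ *$r$-good* if $h\le r-2|X|$ and $\sup h\ge-3r$. The maximum of such a function is attained in $|X|\le2r$. Let $a_*$ be the value of $a'$ for $a=2$.

**Lemma 5.2.** *If $H_0\in\mathcal S$, $h_0\le R-a_*|X|$ and $\sup h_0\ge-R$, then*

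$$
\mathbb P\big(h_x\text{ is $r$-good for all }x\le T_0N^3\big)\ge1-C_Re^{-cr}.
$$

*Proof.* The upper bound is Lemma 5.1. If it holds but $\sup h_x<-3r$, then $h_x\le-r-|X|$.

Take $k=1$ and $z=w=-\varepsilon_0/2$. By (5.2), $\hat g\ge-C-|X|/2$ with probability at least $1/2$. In that case (5.3) gives $D\ge1/2$ for all starting values in $[C+1-r,\,C+2-r]$. So $\Phi_x\ge ce^{\varepsilon_0r}$, by (5.1). Since $\Phi_0\le C_R$, Doob's inequality completes the proof. ∎

**Lemma 5.3.** *For admissible $(\mathbf z,\mathbf w)$, we have $\Phi_x-e^{-t_x\Lambda}\mathcal D(h_x)\to0$ as $N\to\infty$, uniformly over $x\le T_0N^3$ and over profiles with $h_x\in\mathcal K_R$.*

*Proof.* By compactness and the continuity of $\mathcal D$, we may assume that $t_x\to\tau$ and $h_x\to h$. By (5.1), $\Phi_x$ is $e^{-\tau\Lambda}+o(1)$ times a Riemann sum over the starting values $r_j$. Its terms are expectations of the product of the $D$'s, with weights $\prod_je^{(z_j+w_j)r_j}$.

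The product vanishes unless $r_j\ge-R-\max_{|X|\le2R}|\hat g_j|$ for all $j$. By (5.2), at a uniformly small cost we may therefore assume two things:

- the $r_j$ lie in a compact set;
- the gaps $g_1-h_x$ and $g_{j+1}-g_j$ all exceed $c|X|-C$.

Couple the walks so that they converge locally uniformly. Then the infima of the gaps converge, and for almost every $(r_j)$ their limits are nonzero. If one limit is negative, the product is eventually zero. If all are positive, it tends to 1 by (5.3). So the Riemann sum converges to (3.2). ∎

Convergence of hypographs controls maxima over intervals, but not values at single points. The next estimate fills this gap without any use of monotonicity.

**Proposition 5.4.** *Let $M=x-x^-\ge1$, let $y,y^-\in\mathbb Z$, and put $\Delta=S(x,y;\cdot)-S(x^-,y^-;\cdot)$. For the chain started from any $H_{x^-}\in\mathcal S$,*

$$
\mathbb E\big(H_x(y)-H_{x^-}(y^-)-\Delta'\big)_+\le C_1\frac{(\Delta'')^2}M+C_2M^{1/3},
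$$

*where $C_1,C_2$ depend only on $q$ and $\kappa$.*

*Proof.* We use induction on $M$, simultaneously for all $\kappa$-regular parameters. Call the left side $E$.

*Trivial cases.* Since $H_x(y)-H_{x^-}(y^-)\le(y-y^-)_+$, (2.4) gives $E\le C(|\Delta''|+M)$. For any fixed $c_0$ and $M_0$, this settles the cases $|\Delta''|\ge c_0M$ and $M\le M_0$, once $C_1,C_2$ are large.

In the remaining case, with $c_0$ small, Lemma 2.3 gives $y-y^-\asymp M$. It also gives a number $\alpha$ with

$$
\Delta''(\alpha)=0,\qquad|\alpha|\le C|\Delta''|/M .
$$

*Reduction to step data.* Let $\chi\ge0$ be an independent integer variable with $\mathbb P(\chi\le n)=(q^{n+1};q)_\infty$. It has finite mean. For $G_x(v)=n-(y-v)_+$, the definition of $D$ gives $D(H,G_x)=\mathbb P(\chi\le H(y)-n)$. By Proposition 4.3 and (4.4),

$$
\mathbb P\big(H_x(y)-\chi\ge n\big)\le\mathbb P\big(H_{x^-}(y^-)+\tilde H_M(y-y^-)\ge n\big).
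$$

Here $\tilde H$ is the rotated model with step data. The function $\tilde S(M,y-y^-;\cdot)$ of that model is $\Delta$. Thus

$$
E\le C+\mathbb E\big(\tilde H_M(y-y^-)-\Delta'\big)_+ .
$$

*An intermediate point.* Let $M_2=\lceil\theta M\rceil$ and $M_1=M-M_2$, where $\theta$ is small and $M_0\ge1/\theta$. After the substitution (2.2), the parameters are $\kappa/2$-regular if $c_0$ is small. Apply Lemma 5.2 to them with $N=M^{1/3}$, and let $y^*$ be a row at which the rescaled profile at position $M_1$ is maximal. Put

$$
S_1=\tilde S(M_1,y^*;\cdot),\quad S_2=\Delta-S_1,\quad \xi_1=\tilde H_{M_1}(y^*)-S_1'(\alpha),\quad \xi_2=S_1''(\alpha)=-S_2''(\alpha).
$$

Lemma 5.2 gives $\mathbb E(\xi_1)_+\le CM^{1/3}$ and $\mathbb E\,\xi_2^2\le CM^{4/3}$. By (2.4), $S_i$ involves at most $C(M_i+|\xi_2|)$ rows. Taylor's formula then gives

$$
|S_1'(\alpha)-S_1'|\le C\big(\alpha^2M+\xi_2^2/M\big),\qquad|S_2''|\le C\big(|\xi_2|+|\alpha|M_2\big).
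$$

*The induction step.* Apply the induction hypothesis to the last $M_2$ columns, conditionally on $\tilde H_{M_1}$. Adding the bounds, we find

$$
E\le(C+CC_1\theta)\frac{(\Delta'')^2}M+\Big(C+\frac{CC_1}\theta+C_2(2\theta)^{1/3}\Big)M^{1/3},
$$

where $C$ does not depend on $\theta,C_1,C_2$. The induction closes if we choose $\theta$ small, and then $M_0$, $C_1$ and $C_2$ large, in this order. ∎

## 6. KPZ asymptotics for inhomogeneous vertex models

We can now prove the main result. The notation is that of (2.5).

**Theorem 6.1.** *Fix $q\in(0,1)$ and $\kappa>0$. For each $N$, take any $\kappa$-regular parameters and any initial profile $H_0$ that is constant far below. Assume that $h_0\le C_0(1+|X|)$ with $C_0$ independent of $N$, and that $h_0\to f\in\mathrm{UC}$ as $N\to\infty$. Let $(x_i,y_i)$, $1\le i\le n$, be lattice points depending on $N$ such that*

$$
T(x_i,y_i)\to T_i>0,\qquad X(x_i,y_i)\to X_i\in\mathbb R .
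$$

*Then, in distribution,*

$$
\left(\frac{S'(x_i,y_i)-H_{x_i}(y_i)}N\right)_{i=1}^n\longrightarrow\big(\mathfrak h(T_i,X_i)\big)_{i=1}^n,
$$

*where $\mathfrak h$ is the KPZ fixed point started from $f$.*

*Proof.* Filling all sufficiently high rows of $H_0$ changes neither the hypotheses nor the observed heights. So we may assume $H_0\in\mathcal S$. For bounded $X(x,y)$ we have $T(x,y)=t_x+O(1/N)$, and by (2.6) all columns involved are $O(N^3)$.

In Steps 1–3 we consider a single column $x$ with $t_x\to t>0$. In Steps 1 and 2 we also assume that $h_0\le R-a_*|X|$ for some $R$.

*Step 1. Convergence of hypographs.* Pass to a subsequence along which $h_x$ converges in distribution to some $h_*$. Fix a large $r$. Let $\sigma$ be the first position at which the rescaled profile is not $r$-good, or $x$ if that comes first.

Crossing a column can only decrease $H$. It changes $S'$ by $O(1)$ and $X$ by $O(N^{-2})$. Since $h_{\sigma-1}$ is $r$-good, we get $\max_{|X|\le2r+1}h_\sigma\ge-3r-1$. So $\Phi_\sigma$ is bounded, by (5.4).

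By a union bound, with probability tending to 1 the variables of Lemma 2.4 satisfy $V_y\le N(1+|X|)$ in all rows and in all columns up to $x$. The bound $h_{\sigma-1}\le r-2|X|$ has the form $H_{\sigma-1}\ge\lambda$ with $\nabla\lambda=\rho_y+O(1/N)$. On this event Lemma 2.4 therefore gives $h_\sigma\le r+2-|X|$, and so $h_\sigma\in\mathcal K_{3r+2}$.

Along a further subsequence, $(t_\sigma,h_\sigma,h_x)$ converges in distribution to some $(\tau,h,h_*)$. Optional stopping gives $\mathbb E\,\Phi_\sigma=\Phi_0$, and Lemma 5.3 turns this into

$$
\mathbb E\big[e^{-\tau\Lambda}\mathcal D(h)\big]=\mathcal D(f).
$$

By Proposition 3.3, $\mathbb E\,F(t+s-\tau,h)=F(t+s,f)$ for all $s>0$.

By Lemma 5.2, $(\tau,h)=(t,h_*)$ with probability at least $1-Ce^{-cr}$. Letting $r\to\infty$, we see that $h_*\in\mathrm{UC}$ almost surely and that $\mathbb E\,F(s,h_*)=F(t+s,f)$. Thus the fixed points started from $h_*$ and from $\mathfrak h(t,\cdot)$ have the same law at every time $s>0$. Letting $s\downarrow0$ shows that $h_*$ has the law of $\mathfrak h(t,\cdot)$.

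*Step 2. Values at points.* Let $X^N\to X$, and let $(\mathfrak h(t,\cdot),Y)$ be a subsequential limit of $(h_x,h_x(X^N))$, with $Y\in[-\infty,\infty]$. Convergence of hypographs gives $Y\le\mathfrak h(t,X)$.

Choose $x^-$ with $t_{x^-}\to t-\varepsilon$, and let $m_\varepsilon$ be the maximum of $h_{x^-}$ over $[X-\varepsilon,X+\varepsilon]$. Apply Proposition 5.4 conditionally on $H_{x^-}$, starting from the maximizing row. By (2.6), $M\asymp\varepsilon N^3$, and so

$$
\mathbb E\big(m_\varepsilon-h_x(X^N)\big)_+\le C\varepsilon^{1/3}+o(1).
$$

By Step 1, the limit of $m_\varepsilon$ stochastically dominates $\mathfrak h(t-\varepsilon,X)$. Letting $\varepsilon\to0$ and using (F1), we find that $Y$ stochastically dominates $\mathfrak h(t,X)$. Hence $Y=\mathfrak h(t,X)$ almost surely. We have proved the following for rapidly decreasing data.

> $(\ast)$ The maxima of $h_x$ over finitely many compact intervals, and its values at finitely many convergent sequences of points, converge jointly to those of $\mathfrak h(t,\cdot)$.

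Conversely, $(\ast)$ implies joint convergence of the hypograph, as one sees by using all rational intervals.

*Step 3. General initial data.* Let $I_j$ be the intervals and points in $(\ast)$; we may take the points to be lattice points. Let $E_{\mathbf r}$ be the event that $h_x\le r_j$ at the lattice points of $I_j$, for all $j$. Let $G_x\in\mathcal S^*$ be the smallest profile that satisfies these constraints, so that $E_{\mathbf r}=\{H_x\ge G_x\}$.

On $E_{\mathbf r-\varepsilon}$ we have $H_x\ge G_x+\lfloor\varepsilon N\rfloor$. In the product $D(H_x,G_x)$, the rows below all the $I_j$ contribute 1. The nontrivial factors from rows above all the $I_j$ have the form $1-q^v$ with distinct $v$. There are $O(N^2)$ other rows. Therefore

$$
\mathbb P(E_{\mathbf r-\varepsilon})-o(1)\le\mathbb E\,D(H_x,G_x)\le\mathbb P(E_{\mathbf r}).\tag{6.1}
$$

Let $H_0^L$ agree with $H_0$ for $|X|\le L$, and let it have no paths below this window and a path in every row above it. Then $h_0^L\le h_0$. Along a subsequence, for all large integers $L$, $h_0^L$ converges to some $f^L\le f$ that equals $f$ on $(-L,L)$. Steps 1 and 2 apply to these data, and $f^L\to f$ as $L\to\infty$.

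Take $a=C_0+2$ in Lemma 5.1. The slopes of $g_x$ away from the $I_j$ have order $N$, so $g_x\ge-R+a'|X|$ for some fixed $R$. Run the reversed chain from $G_x$ down to position 0. The rotated form of Lemma 5.1 gives, with probability at least $1-Ce^{-L}$,

$$
g_0\ge C_0+1-L+a|X| .
$$

On this event $g_0-h_0\ge1+|X|$ for $|X|\ge L$, and the same is true with $h_0^L$. The rows outside the window then contribute $1-o(1)$ to both $D(H_0,G_0)$ and $D(H_0^L,G_0)$, and the remaining factors coincide. By Proposition 4.3,

$$
\big|\mathbb E\,D(H_x,G_x)-\mathbb E\,D(H_x^L,G_x)\big|\le Ce^{-L}+o(1).
$$

Combine this with (6.1) for both chains. Let $N\to\infty$, then $L\to\infty$, then $\varepsilon\to0$. By (F1), $(\ast)$ holds for $H_0$.

We also need a linear bound at position $x$. Take the smallest $G_x$ with $g_x\le R+a'|X|$ at the lattice points with $|X|\le L$. Then $g_x\ge R-1+a'|X|$ everywhere. The same rotated lemma gives $g_0-h_0\ge1+|X|$ on $\mathbb R$ with probability at least $1-Ce^{-R}$. Apply Proposition 4.3 and (5.3), and let $L\to\infty$. We obtain

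$$
\mathbb P\big(h_x\le R+1+a'|X|\big)\ge1-Ce^{-R}-o(1).\tag{6.2}
$$

*Step 4. Several times.* Suppose that several of the points have the same limiting time, and let $x^-$ be the smallest of their columns. Replace each such point $(x_i,y_i)$ by a point $(x^-,y_i^-)$ at which $S''$ differs by $O(1)$.

Since $x_i-x^-=o(N^3)$, Proposition 5.4 shows that the rescaled height at the old point is at least that at the new point, up to $o(1)$ in probability. By $(\ast)$ the two have the same limit law. So their difference tends to zero in probability, and we may assume that points with equal limiting times lie in one column.

Now use induction on the number of distinct times, and let $x$ be the first of the columns. By $(\ast)$, (6.2) and Skorokhod's theorem, we may assume along a subsequence that $h_x$ and its observed values converge almost surely, with a common random linear bound.

Restart the chain with the origin at $(x,y_x)$. Up to $o(1)$, and after an integer shift of heights, this subtracts $t_x$ from $T$ and leaves $X$ and $h$ unchanged. Apply the induction hypothesis conditionally on $H_x$. The Markov property of $\mathfrak h$ completes the proof. ∎

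For step data, $f$ is the narrow wedge at 0. Then $\mathfrak h(1,X)+X^2$ is the Airy$_2$ process [MQR], which therefore describes the height function of [B] at several points. At one point we obtain the following.

**Corollary 6.2.** *Consider the model with step data, and a sequence of points $(x,y)$ with $x\to\infty$. Suppose that $\alpha$ solves $S''(x,y;\alpha)=0$, and that the parameters become $\kappa$-regular after the substitution (2.2), with $\kappa$ fixed. Then*

$$
\lim\mathbb P\left(\frac{S'(x,y;\alpha)-H_x(y)}{\big(-S'''(x,y;\alpha)/2\big)^{1/3}}\le r\right)=F_{\rm GUE}(r).
$$

*Proof.* Make the substitution (2.2), and apply Theorem 6.1 with $N=(-S'''/2)^{1/3}$. This tends to infinity by (2.4), and we have $T=1$ and $X=0$. ∎

**Example 6.3.** Take homogeneous parameters $s_x\equiv s\in(-1,0)$, $\xi_x\equiv1$, $u_y\equiv u$. The equation for $\alpha$ is $y/x=B''(\alpha)/A''(\alpha)$. By the proof of Lemma 2.3, the right side is strictly increasing. As $e^\alpha$ runs over $(0,|s|)$, it covers the interval

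$$
\Big(\frac{1-s^2}{(1-q)|s|u},\ \infty\Big).
$$

So Theorem 6.1 and Corollary 6.2 hold in all of these directions. For $s=-q^{1/2}$, Corollary 6.2 is the fluctuation statement of [B, Theorem 6.3]. Finite columns with $s=q^{-1/2}$ give that of [B, Theorem 6.1].

**Remark 6.4.** Random parameters and random initial data, independent of the dynamics, are covered by conditioning, with $S$ computed from the realized parameters. Rows grouped as $u,qu,\dots,q^{J-1}u$ give the fused models of [CP] with any finite horizontal spin. By [B, Corollary 5.11], Corollary 6.2 also describes the length of a partition under any matching Macdonald measure, with no need to reduce to the Schur case.

## References

[ACH1] A. Aggarwal, I. Corwin, M. Hegde, *Scaling limit of the colored ASEP and stochastic six-vertex models*, arXiv:2403.01341.

[ACH2] A. Aggarwal, I. Corwin, M. Hegde, *KPZ fixed point convergence of the ASEP and stochastic six-vertex models*, arXiv:2412.18117.

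[B] A. Borodin, *Stochastic higher spin six vertex model and Macdonald measures*, J. Math. Phys. 59 (2018).

[BCG] A. Borodin, I. Corwin, V. Gorin, *Stochastic six-vertex model*, Duke Math. J. 165 (2016).

[BP] A. Borodin, L. Petrov, *Higher spin six vertex model and symmetric rational functions*, Selecta Math. 24 (2018).

[CFG] G. Carinci, C. Franceschini, W. Groenevelt, *$q$-Orthogonal dualities for asymmetric particle systems*, arXiv:2003.07837.

[CD] I. Corwin, E. Dimitrov, *Transversal fluctuations of the ASEP, stochastic six vertex model, and Hall–Littlewood Gibbsian line ensembles*, Comm. Math. Phys. 363 (2018).

[CP] I. Corwin, L. Petrov, *Stochastic higher spin vertex models on the line*, arXiv:1502.07374.

[EJS] E. Emrah, C. Janjigian, T. Seppäläinen, *Right-tail moderate deviations in the exponential last-passage percolation*, arXiv:2004.04285.

[FKZ] C. Franceschini, J. Kuan, Z. Zhou, *Orthogonal polynomial duality and unitary symmetries of multi-species ASEP$(q,\boldsymbol\theta)$ and higher-spin vertex models via $\ast$-bialgebra structure of higher rank quantum groups*, arXiv:2209.03531.

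[IMS] T. Imamura, M. Mucciconi, T. Sasamoto, *Stationary stochastic higher spin six vertex model and $q$-Whittaker measure*, Probab. Theory Related Fields 177 (2020).

[KZ] J. Kuan, Z. Zhou, *Orthogonal dualities of dynamic stochastic higher spin vertex models, using the Drinfeld twister*, arXiv:2305.17602.

[MQR] K. Matetski, J. Quastel, D. Remenik, *The KPZ fixed point*, Acta Math. 227 (2021), 115–203.

[QS] J. Quastel, S. Sarkar, *Convergence of exclusion processes and KPZ equation to the KPZ fixed point*, arXiv:2008.06584.

[R] E. Rains, *A mean identity for longest increasing subsequence problems*, arXiv:math/0004082.

[V] B. Virág, *The heat and the landscape I*, arXiv:2008.07241.
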